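# Tracy–Widom universality beyond the $t^{3/4}$ crossover for random walks in random environment and sticky Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a nearest-neighbour walk in an arbitrary non-degenerate space-time i.i.d. environment. We prove that its quenched tail probability has GUE Tracy–Widom fluctuations at distance $x$ from the mean whenever $t^{3/4}\ll x\le t^{15/17-\varepsilon}$. The law of the environment is fixed, and no ellipticity is assumed. The same holds for every Howitt–Warren flow with non-zero characteristic measure, and there is a corresponding theorem for the extreme of many walkers. For Beta environments we cover the whole range $t^{3/4}\ll x\ll t$. For all environments and all exponents in $(3/4,1)$, we identify the leading correction to the annealed probability.

## 1. Introduction

Let $(\omega_{s,y})$ be i.i.d. with law $\mu$ on $[0,1]$. A walk $S$ starts at $0$. From $y$ at time $s$, it moves to $y+1$ with probability $\omega_{s,y}$ and otherwise stays. (Thus $2S_t-t$ is the usual $\pm1$ walk.) We study
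$$Z=P^\omega(S_t\ge m).$$
Put
$$p=\mathbb E\omega,\quad \kappa=\mathbb E[\omega(1-\omega)],\quad \nu=\frac{\kappa}{\operatorname{Var}\omega},\quad \alpha=p\nu,\quad \gamma=\frac mt,\quad v=\gamma-p .$$
We assume only that $\operatorname{Var}\omega>0$ and $\kappa>0$. This excludes just the deterministic and the $\{0,1\}$-valued environments. The law $\mu_{\rm B}=\mathrm{Beta}(\alpha,\nu-\alpha)$ has the same mean and variance as $\mu$.

Let $\psi$ be the digamma function and $\psi_j$ its $j$-th derivative. For small $v>0$, define a large number $\theta$, and then $I$ and $\rho$, by
$$
\begin{gathered}
\gamma=\gamma(\theta):=\frac{\psi_1(\theta)-\psi_1(\theta+\alpha)}{\psi_1(\theta)-\psi_1(\theta+\nu)},\qquad
I=(1-\gamma)\psi(\theta)+\gamma\psi(\theta+\nu)-\psi(\theta+\alpha),\\
\rho^3=\tfrac t2\big[\psi_2(\theta+\alpha)-(1-\gamma)\psi_2(\theta)-\gamma\psi_2(\theta+\nu)\big].
\end{gathered}\tag{1}
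$$
These are the constants of Barraquand and Corwin [BC] for $\mu_{\rm B}$. By Lemma 4 below,
$$\theta\sim \frac{p(1-p)\nu}{v},\qquad \rho^3\sim\frac{tv^4}{2p^3(1-p)^3\nu^2}.\tag{2}$$
Set
$$\chi=\frac{\log Z+tI+\log\theta}{\rho}\in[-\infty,\infty).$$
We write TW for the GUE Tracy–Widom law and $F_{\rm GUE}$ for its distribution function.

### Results

**Theorem 1.** Fix $\mu$ and $\varepsilon>0$. Let $t\to\infty$ with $t^{3/4}\ll m-pt\ll t$.

(a) If $m-pt\le t^{15/17-\varepsilon}$, then $\chi\Rightarrow\mathrm{TW}$. More generally, if $\mu$ and $\mu_{\rm B}$ share their first $k\ge2$ moments, then $15/17$ can be replaced by $1-\frac2{9k-1}$. This gives $12/13$ for every $\mu$ symmetric about $1/2$.

(b) If $\mu$ is a Beta law, then $\chi\Rightarrow\mathrm{TW}$ with no further restriction.

(c) For every $\mu$, if $m-pt\le t^{1-\varepsilon}$, then
$$\frac1{tv^4}\log\frac Z{\mathbb EZ}\longrightarrow-\frac1{24\,p^3(1-p)^3\nu^2}\quad\text{in probability.}$$

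**Corollary 2.** Run $N$ walks independently in one environment, where $t^{1/2}\ll\log N\le t^{13/17-\varepsilon}$. Let $\theta$ be the solution of $tI+\log\theta=\log N$ with $1\ll\theta\le t^{1/4}$. Under the annealed law,
$$\frac{\max_{i\le N}S^i_t-t\gamma(\theta)}{\rho\theta/\nu}\Rightarrow \mathrm{TW}.$$
The denominator is of order $(t\log N)^{1/6}$.

Now let $\mathsf K$ be the Howitt–Warren flow with zero drift and finite characteristic measure $\Lambda\neq0$, normalised as in [BW]. Its $n$-point motions are sticky Brownian motions. Put $b=2\Lambda([0,1])$ and $\mathsf Z=\mathsf K_{0,\tau}(0,[x,\infty))$. Define $\vartheta,\mathcal I,\varrho$ by
$$\frac x\tau=-\frac{b\,\psi_3(\vartheta)}{2\psi_2(\vartheta)},\qquad \mathcal I=bx\psi_1(\vartheta)+\tfrac12b^2\tau\psi_2(\vartheta),\qquad \varrho^3=-\tfrac14b^2\tau\psi_4(\vartheta)-\tfrac12bx\psi_3(\vartheta).$$

**Theorem 3.** Let $\tau\to\infty$ with $\tau^{3/4}\ll x\ll\tau$. Then
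$$(\log\mathsf Z+\mathcal I+\log\vartheta)/\varrho\Rightarrow\mathrm{TW}$$
in each of the following cases:

- $\Lambda$ is arbitrary and $x\le\tau^{15/17-\varepsilon}$;
- $\Lambda$ is symmetric and $x\le\tau^{12/13-\varepsilon}$;
- $\Lambda$ is uniform.

Moreover, for arbitrary $\Lambda$ and $x\le\tau^{1-\varepsilon}$, we have $\log(\mathsf Z/\mathbb E\mathsf Z)\sim-x^4/(24b^2\tau^3)$ in probability.

### Previous results

*The problem.* Le Doussal and Thiery [LT] and Barraquand and Le Doussal [BL] predicted a crossover from Gaussian to Tracy–Widom fluctuations at distance $t^{3/4}$. Das, Drillick and Parekh proved convergence to the KPZ equation exactly at that scale, for general environments [DDP1] and for Howitt–Warren flows [DDP2]. Combined with [ACQ], this gives Tracy–Widom limits only along sequences that leave the critical scale at an unspecified slow rate.

It is conjectured in [DDP1] that KPZ universality holds at every exponent above $3/4$. For Howitt–Warren flows, the Tracy–Widom question is raised in [SSS] and [BR]. Drillick, Parekh and Sau [DPS] describe the supercritical regime as mostly conjectural. For point probabilities at distance $t^a$, they conjecture a deterministic correction to the logarithm, whose order in our setting is $t^{4a-3}$. Theorem 1(c) proves this for tail probabilities, with the constant, for all $a\in(3/4,1)$.

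*Solvable environments.* Tracy–Widom limits were known only at velocities far from the typical one. For Beta laws they require $\theta<1/2$ [BC, K, OPR]. For the uniform flow they require $\vartheta<1$ [BR]. The obstruction is a family of poles met when deforming contours, and [OPR] states that $\theta\to\infty$ is beyond the reach of its methods.

*General environments.* Groisman, Ramírez, Saglietti and Zaninovich [GRSZ] prove universality in a thin region at the extreme velocity. The paper [OPR] treats environments that vary with $t$ and whose disorder vanishes, also at velocities tending to the extreme one.

To our knowledge, no Tracy–Widom limit was known at any exponent in $(3/4,1)$, even for a Beta law.

*What is not proved here.* Our results concern one-point distributions. For general $\mu$, we do not obtain the Tracy–Widom law beyond the exponent $15/17$. Our estimates allow a shift of order about $tv^7$ in $\log Z$, and this reaches the size of $\rho$ at that exponent.

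### Method

Brockington and Warren [BW] show that among all sticky interactions with a given two-particle motion, there is one that the Bethe ansatz solves. Also, the $n$-particle transition probabilities on the diagonal are the moments of the atoms of the flow, which in the solvable case have size $t^{-1/2}$.

Our proof rests on a comparison principle in which atoms also appear. An arbitrary environment differs from its solvable partner only where three or more particles meet. The cost of exchanging the two is therefore governed by third moments of atoms.

Section 3 analyses the solvable partner. We expand the Bethe integral on a large contour, with strings on only part of it, which removes the obstruction mentioned above. Section 4 bounds the atoms in an arbitrary environment. Section 5 makes the exchange.

Lindeberg replacement was applied to weakly disordered polymers by Krishnan and Quastel [KQ], and was combined with local estimates by Ransford [R]. String expansions and their Mellin–Barnes summation come from [BoC, BCF]. Exponential tilting and two-particle local times are used at the critical scale in [DDP1].

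## 2. Reduction to two uniform theorems

To reach Howitt–Warren flows, we allow $\kappa\to0$. From now on we consider a sequence of triples $(\mu,t,m)$ such that
$$\operatorname{Var}\omega\ge c_0>0,\quad \kappa>0,\quad \gamma=\gamma(\theta),\quad\theta\to\infty,\quad T/\theta^4\to\infty,\qquad\text{where }T:=t\nu^2. \tag{S}$$
Then $p$ stays away from $0$ and $1$, and $\nu\asymp\kappa\le 1/4$. Constants $c,C$ are uniform along the sequence. Estimates are asserted for its sufficiently late terms.

Define
$$h(z)=Iz+\log\Gamma(z+\alpha)-(1-\gamma)\log\Gamma(z)-\gamma\log\Gamma(z+\nu).$$
Then (1) says that $h'(\theta)=h''(\theta)=0$ and $\rho^3=th'''(\theta)/2$.

**Lemma 4.** The function $\gamma(\theta)$ is strictly decreasing for large $\theta$, and (2) holds. In particular $\rho^3\asymp T/\theta^4\to\infty$. For $\operatorname{Re}z\ge\theta/4$,
$$th'(z)=\rho^3\theta^2\Big(\frac{z-\theta}z\Big)^2g(z),\qquad g(z)=1+O(\theta^{-1}),\qquad |\operatorname{Im}g(z)|\le C\frac{|\operatorname{Im}z|}{|z|^2}.\tag{3}$$

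*Proof.* We have $h'=I+\nu^2(\Delta_2-\frac v\nu\Delta_1)$, where
$$\Delta_1(z)=\int_0^1\psi_1(z+\nu a)\,da,\qquad \Delta_2(z)=-\int_0^1\min\{a(1-p),\,p(1-a)\}\,\psi_2(z+\nu a)\,da .$$
Regard these as functions of $\zeta=1/z$ on $\{\operatorname{Re}\zeta\ge0,\ |\zeta|\le1\}$. Stirling's expansion may be differentiated termwise, so their derivatives of each order are uniformly bounded. They are real for real $\zeta$, and
$$\Delta_1=\zeta+O(\zeta^2),\qquad\Delta_2=\tfrac12p(1-p)\zeta^2+O(\zeta^3).$$

The equation $h''(\theta)=0$ reads $v/\nu=\partial_\zeta\Delta_2/\partial_\zeta\Delta_1$ at $\zeta=1/\theta$. The right side is $p(1-p)\zeta+O(\zeta^2)$ and is strictly increasing near $0$.

Taylor's formula at $\zeta=1/\theta$ gives $h'=\nu^2(\zeta-1/\theta)^2g_0(\zeta)$. Here $g_0$ is uniformly Lipschitz, is real on the reals, and equals $\frac12p(1-p)+O(1/\theta)$ for $|\zeta|\le4/\theta$. Thus $\rho^3=Tg_0(1/\theta)/\theta^4$, and we take $g(z)=g_0(1/z)/g_0(1/\theta)$. ∎

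**Theorem 5.** Under (S), if $\mu=\mu_{\rm B}$, then $\chi\Rightarrow\mathrm{TW}$.

**Theorem 6.** Assume (S) and $T\le\theta^{A_0}$ for some fixed $A_0$. Suppose that $\mu$ and $\mu'$ share their first $k\ge2$ moments, and let $Z,Z'$ be the corresponding tail probabilities. Let $\varphi:\mathbb R\to[-1,1]$ be smooth and constant near $\pm\infty$, with $\|\varphi\|_*:=\max_{1\le i\le k+1}\|\varphi^{(i)}\|_\infty\le1$. For each $\varepsilon\in(0,1/4)$,
$$|\mathbb E\varphi(\log Z)-\mathbb E\varphi(\log Z')|\le C\|\varphi\|_*\,T\theta^{-3k-1+k\varepsilon}+C\theta^{-2},$$
with $C$ independent of $\varphi$.

We first deduce the results of Section 1. For $\lambda>0$ put
$$M=1-p+pe^\lambda,\qquad p_\lambda=pe^\lambda/M,$$
and let $b_n$ be the mass function of the $\mathrm{Binomial}(n,p_\lambda)$ law. Let $J$ be the Cramér rate function of $\mathrm{Bernoulli}(p)$, so that $J(p_\lambda)=\lambda p_\lambda-\log M$. We use the standard local estimates
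$$b_n(y)+\sqrt{n+1}\,|b_n(y)-b_n(y-1)|\le\frac C{\sqrt{n+1}}\,e^{-|y-np_\lambda|/\sqrt{n+1}},\tag{4}$$
$$b_n(y)\ge c/\sqrt n\qquad\text{for }|y-np_\lambda|\le\sqrt n,\ n\ge n_0.\tag{5}$$
They are uniform for $p_\lambda$ in compact subsets of $(0,1)$. The first follows from Fourier inversion with the contour shifted by $\pm(n+1)^{-1/2}$. The second is the local limit theorem.

**Proof of Theorem 1.** Part (b) is Theorem 5. For the other parts we prove two statements under (S).

**(i)** *If $\mu$ and $\mu_{\rm B}$ share $k$ moments and $T\le\theta^{(9k-1)/2-\eta}$ for some $\eta>0$, then $\chi\Rightarrow\mathrm{TW}$.*

Apply Theorem 6 with $\mu'=\mu_{\rm B}$ and $\varphi(s)=\varphi_0((s+tI+\log\theta)/\rho)$, for a fixed test function $\varphi_0$. The main error term is
$$C\rho^{-1}T\theta^{-3k-1+k\varepsilon}\le CT^{2/3}\theta^{-3k+1/3+k\varepsilon}.$$
This tends to zero for small $\varepsilon$, so (i) follows from Theorem 5.

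**(ii)** *If $T\le\theta^{A_0}$, then $\rho^{-3}\log(Z/\mathbb EZ)\to-1/12$ in probability.*

Repeat the preceding argument with $k=2$ and with $\rho^3$ in place of $\rho$ in the test function. It shows that $\rho^{-3}(\log Z+tI+\log\theta)\to0$ in probability.

Choose $\lambda$ with $p_\lambda=\gamma$. By (4) and (5),
$$\mathbb EZ=e^{-tJ(\gamma)}\sum_{y\ge m}b_t(y)e^{-\lambda(y-m)}\asymp\frac{e^{-tJ(\gamma)}}{\lambda\sqrt t},\qquad \lambda\sqrt t\asymp\theta\rho^{3/2}.$$
It remains to compare $I$ with $J(\gamma)$. For $z>0$, the substitution $e^\lambda=1+\nu/z$ gives
$$h(z+1)-h(z)=I+\log M-\lambda\gamma.$$
The right side is convex in $\lambda$, with minimum $I-J(\gamma)$. By (3), uniformly for $|z-\theta|\le2$,
$$t\big(h(z+1)-h(z)\big)\sim\rho^3\big((z-\theta+\tfrac12)^2+\tfrac1{12}\big).$$
So there is a local minimum in this interval, and it is global by convexity. Hence $t(I-J(\gamma))\sim\rho^3/12$, which proves (ii).

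For fixed $\mu$ we have $T\asymp t$ and $\theta\asymp1/v$. Thus (i), (ii) and (2) give (a) and (c). ∎

**Proof of Corollary 2.** We have $I\asymp\theta^{-2}$, so $v\asymp(t^{-1}\log N)^{1/2}$ lies in the range of Theorem 1(a). Take $m=\lceil t\gamma(\theta)+y\rho\theta/\nu\rceil$. This changes $\theta$ and $\rho$ by factors $1+o(1)$. Since $dI/d\gamma=\psi(\theta+\nu)-\psi(\theta)\sim\nu/\theta$, it changes $tI+\log\theta$ by $y\rho+o(\rho)$. Therefore $\rho^{-1}\log(NZ)\Rightarrow\mathrm{TW}-y$, and
$$\mathbb P(\max_i S^i_t<m)=\mathbb E(1-Z)^N\to F_{\rm GUE}(y).\qquad∎$$

**Proof of Theorem 3.** We use the following theorem of Howitt and Warren ([HW]; see also [BW, §5.1]). Suppose $\mu_\delta$ has mean $1/2$ and $\delta^{-1}q(1-q)\mu_\delta(dq)\Rightarrow\Lambda$ as $\delta\to0$. Then the annealed law of $n$ walks $2S_t-t$, with space scaled by $\delta$ and time by $\delta^2$, converges to the $n$-point motion of $\mathsf K$.

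For uniform $\Lambda$, take $\mu_\delta=\mathrm{Beta}(b\delta,b\delta)$. In general, let $\Lambda_\delta$ be the image of $\Lambda$ under the nearest-point map onto $[\sqrt\delta,1-\sqrt\delta]$. The measure $\delta\Lambda_\delta(dq)/(q(1-q))$ has mass $O(\sqrt\delta)$. Add atoms at $0$ and $1$ to obtain a probability law $\mu_\delta$ with mean $1/2$. It is symmetric if $\Lambda$ is.

Fix $(\tau,x)$, and take $t=\lfloor\tau/\delta^2\rfloor$ and $m=\lceil(t+x/\delta)/2\rceil$. The moment $\mathbb EZ^n$ is the probability that $n$ walks all end at or above $m$. It converges to $\mathbb E\mathsf Z^n$, because each limiting coordinate is Gaussian. Hence $Z\Rightarrow\mathsf Z$.

Also $\operatorname{Var}\omega\to1/4$, $T\to4b^2\tau$, $v/\nu\to x/(4b\tau)$, $\Delta_1\to\psi_1$ and $\Delta_2\to-\psi_2/8$. It follows that $(\theta,tI,\rho)\to(\vartheta,\mathcal I,\varrho)$.

Given a sequence of pairs $(\tau,x)$, choose $\delta$ for each term so small that all these approximation errors tend to zero along the sequence. The resulting discrete sequence satisfies (S). Now apply (i), (ii) and Theorem 5, noting that $\vartheta\sim b\tau/x$ and $\varrho^3\sim x^4/(2b^2\tau^3)$. ∎

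## 3. The solvable environment: proof of Theorem 5

The input is the Bethe ansatz moment formula of Barraquand and Corwin [BC, §§1.2 and 1.4]. In our notation it states that
$$\mathbb EZ^n=\mathcal M_n[f]:=\oint\!\cdots\!\oint\prod_{a<a'}\frac{z_a-z_{a'}}{z_a-z_{a'}-1}\prod_{a=1}^nf(z_a)\frac{dz_a}{2\pi \mathrm i},\qquad f(z)=\frac{(z+\alpha)^t}{z^{t-m+1}(z+\nu)^m}.\tag{6}$$
All contours enclose $0$ and exclude $-\nu$. For $a<a'$, the contour of $z_a$ encloses that of $z_{a'}$ shifted by $1$. We take the boundaries of the rectangles $[-3\nu/4,L_a]\times[-L_a,L_a]$, with $L_a\ge L_{a+1}+2$ and $L_n$ large.

### 3.1 A Fredholm formula on a large contour

Define $x_0$ and $R$ by
$$R=\sqrt{x_0(x_0+\nu)}=\tfrac43(\theta-\rho^{-1}-x_0).$$
Both equal $4\theta/7+O(1)$. Put $w_*=x_0+\mathrm iR$.

Let $\mathcal C_L$ be the left half of the circle $|w-x_0|=R$. Let $\mathcal C_R$ consist of the two segments from $\theta-\rho^{-1}$ to $w_*$ and $\bar w_*$. Their directions are $(-3\pm4\mathrm i)/5$.

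The positively oriented contour $\mathcal C=\mathcal C_L\cup\mathcal C_R$ bounds a closed convex set $D$, whose leftmost point lies in $(-\nu/2,0)$. Put
$$\mathcal C'=\{w\in\mathcal C:w+1\notin D\}.$$
This consists of $\mathcal C_R$ and two arcs of length less than $2$ adjacent to $w_*$ and $\bar w_*$. We need three geometric facts.

**(G1)** If $w\in\mathcal C_R$ and $j\ge1$, or if $w\in\mathcal C'$ and $j\ge2$, then $\operatorname{dist}(w+j,D)\ge4/5$.

This holds because $D$ lies in the wedge spanned by $\mathcal C_R$.

**(G2)** If $w,w'\in\mathcal C_L$, then $|w+1-w'|\ge c/\theta$.

If $\operatorname{Re}w\le x_0-3/4$, then $|w+1-x_0|^2\le R^2-1/2$. Otherwise $\operatorname{Re}(w+1-w')\ge1/4$.

**(G3)** The function $U(w')=\int_{\mathcal C_L}|w+1-w'|^{-1}|dw|$ satisfies $\int_{\mathcal C_R}U^3|dw'|\le C\theta$.

Indeed $U\le C\log(C\theta^2/|P|)$, where $P(w')=|w'-1-x_0|^2-R^2$. On each segment, $P$ is a monic quadratic in arclength.

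The kernel below is unbounded, so we need a variant of Hadamard's bound. Write $\mathcal D(\mathcal K)=\sum_{n\ge0}\frac1{n!}\int\det[\mathcal K(w_i,w_l)]_{i,l\le n}$. On $\mathcal C$ the measure is $dw/(2\pi\mathrm i)$, and estimates use its total variation.

**Lemma 7.** Let $\mathcal K=\mathcal R+\mathcal S$ be a kernel on a disjoint union $X_L\sqcup X_R$. Suppose that $|\mathcal R(w,w')|\le\beta(w)$ and that $\mathcal S$ vanishes outside $X_L\times X_R$. If $B=\int\beta$ and $\eta=\iint|\mathcal S(w,w')|\beta(w')$ are finite, then $\mathcal D(\mathcal K)$ converges absolutely, and
$$|\mathcal D(\mathcal K)-\mathcal D(\mathcal R)|\le\sum_{N}\frac{N^{N/2}}{N!}\big((B+\eta)^N-B^N\big).$$

*Proof.* Expand the $n\times n$ determinant according to the $s$ entries taken from $\mathcal S$. In a non-zero term, their row indices are disjoint from their column indices. There are $n!/(s!\,l!)$ such choices, where $l=n-2s$. Apply Hadamard's inequality to the complementary minor. The absolute integral of the term is then at most $(s+l)^{(s+l)/2}\eta^sB^l$. Sum over $s$ and $l$, noting that $s=0$ gives $\mathcal D(\mathcal R)$. ∎

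Put $f_j(w)=f(w)f(w+1)\cdots f(w+j-1)$. Call $(w,j)$ a *string* if $w\in\mathcal C$ and $j=1$, or if $w\in\mathcal C'$ and $j\ge2$.

**Proposition 8.** For $u>0$ we have $\mathbb Ee^{-uZ}=\mathcal D(\mathcal K)$, where
$$\mathcal K(w,w')=\sum_{j:\ (w,j)\text{ is a string}}\frac{(-u)^jf_j(w)}{w+j-w'},\qquad w,w'\in\mathcal C .$$

*Proof.* Given strings $(w_i,j_i)_{i\le l}$, write
$$w_i^+=w_i+j_i,\qquad \mathcal W=\det\Big[\frac1{w_i^+-w_{i'}}\Big],\qquad\Pi(z)=\prod_i\frac{z-w_i}{z-w_i^+},\qquad r_i=\operatorname*{Res}_{z=w_i^+}\Pi .$$
A superscript $(i)$ means that the $i$-th string is deleted. Cauchy's determinant formula and the expansion of $\Pi$ at infinity give
$$\mathcal Wr_i=\mathcal W^{(i)}\Pi^{(i)}(w_i),\qquad\sum_ir_i=\sum_ij_i.\tag{7}$$
In particular, $\mathcal Wr_i$ does not depend on $j_i$. Letting $j_i\to\infty$ shows that it is the determinant $\mathcal W$ with row $i$ replaced by ones.

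All these determinants are absolutely integrable. By (G1) and (G2), an entry can be unbounded only if $j_i=1$, $w_i\in\mathcal C_L$ and $w_{i'}\in\mathcal C_R$. In each term of a determinant, such entries involve disjoint pairs of variables, so (G3) applies.

Contract $z_n,z_{n-1},\dots$ in (6) to $\mathcal C$, one at a time. We claim that after $N$ contractions,
$$\mathbb EZ^n=N!\sum_l\frac1{l!}\sum_{j_1+\dots+j_l=N}\int\mathcal W\,\mathcal M_{n-N}[f\Pi]\prod_{i=1}^l f_{j_i}(w_i)\frac{dw_i}{2\pi\mathrm i},\tag{8}$$
where the integral is over strings. This is trivial for $N=0$.

Contract the next variable, with the $w_i$ fixed outside a null set. The poles crossed are exactly the points $w_i^+\notin D$, that is, those with $w_i\in\mathcal C'$. Such a residue lengthens string $i$ by one and contributes the factor $r_i$. The remaining integral over $w\in\mathcal C$ creates a string of length one and contributes the factor $\Pi(w)$. In both cases, the factors involving the outer variables telescope to the new $\Pi$.

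By (7), the resulting weight is in both cases $\mathcal Wr_i$ evaluated on the new configuration, where $i$ labels the string that received the point. Symmetrise over the label of a newly created string. The total weight of a configuration is then $\mathcal W\sum_ir_i=(N+1)\mathcal W$. This proves (8).

Now take $N=n$, multiply by $(-u)^n/n!$ and sum over $n$. Since $f(z)\to0$ at infinity, $\sum_ju^j|f_j(w)|$ is bounded on $\mathcal C'$. Lemma 7 on the space of strings, with (G1)–(G3), therefore gives absolute convergence. Summing over the lengths inside each row of the determinant proves the formula. ∎

### 3.2 Descent estimates

**Lemma 9.**

(a) $\operatorname{Re}h(z)\le h(\theta)$ on the line $\operatorname{Re}z=\theta$.

(b) $t\operatorname{Re}(h(w)-h(\theta))\ge c\rho^3|w-\theta|^3-C$ for $w\in\mathcal C'$.

(c) If $w\in\mathcal C'$, $|w-\theta|\ge1$ and $0\le s\le\theta-\operatorname{Re}w$, then $t\operatorname{Re}h'(w+s)\le-c\rho^3|w-\theta|^2$.

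*Proof.* By symmetry we work in the upper half-plane.

(a) Let $\phi=\arg z\in(0,\pi/2)$. By (3), $\arg h'(z)=\pi-2\phi+O(\theta^{-1}\sin2\phi)$, which lies in $(0,\pi)$. So $\operatorname{Re}h$ decreases as $\operatorname{Im}z$ increases.

For the other parts, put $a(z)=\arg(z-\theta)-\arg z$. When $\operatorname{Re}z\ge\theta/4$ and $|z|\le2\theta$, (3) gives
$$t|h'(z)|\asymp\rho^3|z-\theta|^2,\qquad\arg h'(z)=2a(z)+o(1).$$

(b) Let $e_*=(-3+4\mathrm i)/5$, whose argument is $126.86\ldots^\circ$. Take $z=\theta+se_*$ with $0<s\le5\theta/7+O(1)$. Then $0\le\arg z\le45^\circ+o(1)$, so $\arg(e_*h'(z))\in[290^\circ,381^\circ]$. Integrating gives $t\operatorname{Re}(h(z)-h(\theta))\ge c\rho^3s^3$.

A point of $\mathcal C_R$ is obtained from such a $z$ by subtracting $\rho^{-1}$. This changes $th$ by $O(1+\rho^2s^2)$. On the short arc, $th$ differs from $th(w_*)$ by $O(\rho^3\theta^2)$. Both errors can be absorbed.

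(c) For $z=w+s$ we have $\arg(z-\theta)\in[90^\circ,127^\circ]$, $\arg z\in[0,46^\circ]$ and $\operatorname{Im}z\le4\theta/7+O(1)$. If $\operatorname{Re}z\ge3\theta/4$, then $\arg z\le38^\circ$. Otherwise $\arg(z-\theta)\ge113^\circ$. In either case $a(z)\in[52^\circ,127^\circ]$, so $\operatorname{Re}h'(z)\le-c|h'(z)|$. Finally, $|z-\theta|\ge\operatorname{Im}w\ge c|w-\theta|$. ∎

### 3.3 The limit

Fix $y\in\mathbb R$ and take $u=\theta e^{tI-y\rho}$, so that $uZ=e^{\rho(\chi-y)}$. Put
$$G(z)=\frac{u^z\,\Gamma(z+\alpha)^t}{\Gamma(z)^{t-m+1}\Gamma(z+\nu)^m}=e^{th(z)-y\rho z}\frac{\theta^z}{\Gamma(z)} .$$
Then $u^jf_j(w)=G(w+j)/G(w)$.

We use two facts about the last factor. The logarithmic derivative of $\theta^z/\Gamma(z)$ is bounded on $\{\operatorname{Re}z\ge\theta/4,\ |z|\le2\theta\}$. Also, the product formula for $\Gamma$ gives
$$|\Gamma(\operatorname{Re}z)/\Gamma(z)|\le e^{\pi|\operatorname{Im}z|/2}\qquad(\operatorname{Re}z\ge1/2).\tag{9}$$

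**Rows $w\in\mathcal C'$.** Let $d(w)=\operatorname{dist}(\theta-\operatorname{Re}w,\mathbb Z)$, which is positive almost everywhere. Then
$$\mathcal K(w,w')=\sum_{1\le j<\theta-\operatorname{Re}w}\frac{(-1)^jG(w+j)}{G(w)(w+j-w')}-\int_{\theta+\mathrm i\mathbb R}\frac\pi{\sin\pi(z-w)}\frac{G(z)}{G(w)}\frac{dz}{2\pi\mathrm i\,(z-w')}.\tag{10}$$
To see this, move the line to the right and collect residues. The move is justified by (9) and the superexponential growth of $\Gamma(\operatorname{Re}z)$.

The finite sum is empty unless $|w-\theta|\ge1$. In that case Lemma 9(c) gives
$$|G(w+j)/G(w)|\le e^{-cj\rho^3|w-\theta|^2}.\tag{11}$$

For the integral, use Lemma 9(a,b), (9), and the bound $|\sin\pi s|^{-1}e^{\pi|\operatorname{Im}s|/2}\le C/\operatorname{dist}(s,\mathbb Z)$. They show that the integrand is at most
$$\frac{Ce^{-c\rho^3|w-\theta|^3}}{\operatorname{dist}(z-w,\mathbb Z)\,|z-w'|}.\tag{12}$$
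Since $\operatorname{Re}(z-w')\ge1/\rho$, the Cauchy–Schwarz inequality bounds the integral by
$$C(\rho/d(w))^{1/2}e^{-c\rho^3|w-\theta|^3}.$$

**Rows $w\in\mathcal C_L$.** Put $\xi=w/(w+\nu)$. Because $R^2=x_0(x_0+\nu)$, the modulus $|\xi|$ is a constant in $[1/2,1]$ on $\mathcal C_L$. Moreover
$$|wf(w)|^{2/t}=\frac{|p+(1-p)\xi|^2}{|\xi|^{2(1-\gamma)}},\qquad |p+(1-p)\xi|^2=p+(1-p)|\xi|^2-p(1-p)\frac{\nu^2|\xi|^2}{|w|^2}.$$
Since $|w|\le|w_*|$, it follows that
$$\Big|\frac{f(w)}{f(w_*)}\Big|\le\frac{|w_*|}{|w|}\,e^{-cT(|w|^{-2}-|w_*|^{-2})}\le C\theta .$$
Applying (11) at $w_*$ with $j=1$, we obtain $u|f(w)|\le e^{-c\rho^3\theta^2}$ on $\mathcal C_L$.

**Conclusion.** Let $\mathcal S$ be the $j=1$ term of $\mathcal K$ restricted to $\mathcal C_L\times\mathcal C_R$, and let $\mathcal R=\mathcal K-\mathcal S$. By (G1), (G2) and the bounds above, we may take
$$\beta(w)=Ce^{-c\rho^3|w-\theta|^2}\mathbf 1_{|w-\theta|\ge1}+C(\rho/d(w))^{1/2}e^{-c\rho^3|w-\theta|^3}\mathbf 1_{w\in\mathcal C'}$$
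in Lemma 7.

The integral of $\beta$ over $|w-\theta|>1/2$ tends to zero. On the rest of the contour $d(w)\ge1/\rho$, so $\beta\le C\rho e^{-c\rho^3|w-\theta|^3}$. Thus $B$ is bounded. By (G3) and Hölder's inequality, $\eta\le(\rho\theta)^Ce^{-c\rho^3\theta^2}\to0$. Lemma 7 and Hadamard's inequality therefore allow us to discard $\mathcal S$ and restrict to $|w-\theta|\le1/2$.

Substitute $w=\theta+V/\rho$, $w'=\theta+V'/\rho$ and $z=\theta+\zeta/\rho$. By (3), (12) and dominated convergence,
$$\rho^{-1}\mathcal K(w,w')\to-\mathcal K_\infty(V,V'),\qquad \mathcal K_\infty(V,V')=\int_{\mathrm i\mathbb R}\frac{e^{\zeta^3/3-y\zeta}}{e^{V^3/3-yV}}\frac{d\zeta}{2\pi\mathrm i\,(\zeta-V)(\zeta-V')}.$$
Here $V$ and $V'$ lie on the upward-oriented contour $-1+\mathbb R_+(-3\pm4\mathrm i)$. The rescaled kernels are dominated by $Ce^{-c|V|^3}$, so the Fredholm series converges to $\det(1-\mathcal K_\infty)$.

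This is the standard contour representation of $F_{\rm GUE}(y)$. Indeed, bend the $\zeta$-contour to the directions $e^{\pm\mathrm i\pi/3}$, write $(\zeta-V)^{-1}=\int_0^\infty e^{-s(\zeta-V)}ds$, and interchange the two resulting operators. The result is the Airy kernel on $(y,\infty)$.

We have shown that $\mathbb E\exp(-e^{\rho(\chi-y)})\to F_{\rm GUE}(y)$ for every $y$. Since $\rho\to\infty$ and $F_{\rm GUE}$ is continuous, $\chi\Rightarrow\mathrm{TW}$. ∎

## 4. Atoms in a general environment

In Sections 4 and 5 we assume the hypotheses of Theorem 6 and put
$$\ell=\lceil\kappa^{-2}\theta^{4-\varepsilon}\rceil .$$
Then $1\ll t/\ell\le\theta^{A_0}$. A quantity is *negligible* if it is $O(\theta^{-A})$ for every $A$.

*Row* $j$ of the environment is $(\omega_{j,y})_y$. Call an environment *admissible* if its entries are independent, are identically distributed within each row, and all satisfy $\mathbb E\omega=p$ and $\mathbb E[\omega(1-\omega)]=\kappa$. All estimates below are uniform over admissible environments.

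Let $K_{s,s'}(y,x)$ be the quenched transition probability and $K_{s,s'}(y,{\ge}x)$ its tail. Put
$$\hat K_{s,s'}(y,x)=K_{s,s'}(y,{\ge}x)-K_{s,s'}(y-1,{\ge}x).$$
Then $\hat K_{s',s'}(y,x)=\mathbf 1_{y=x}$, and the backward equation gives
$$\hat K_{s,s'}(y,x)=\omega_{s,y}\hat K_{s+1,s'}(y+1,x)+(1-\omega_{s,y-1})\hat K_{s+1,s'}(y,x).$$
Thus $z\mapsto\hat K_{s,s'}(x-z,x)$ is the quenched law of a walk after $s'-s$ steps in the reflected, time-reversed environment. That environment is again admissible. In particular, tails increase with the starting point.

For $s\le a\le a'\le s'$, the Markov property gives
$$K_{s,s'}(y,{\ge}x)=\sum_{y',x'}K_{s,a}(y,y')\,K_{a,a'}(y',{\ge}x')\,\hat K_{a',s'}(x',x).\tag{13}$$
Taking $a=j$ and $a'=j+1$, we see that the tail is affine in each entry, with
$$\frac{\partial K_{0,L}(0,{\ge}x)}{\partial\omega_{j,y}}=K_{0,j}(0,y)\,\hat K_{j+1,L}(y+1,x).\tag{14}$$

Fix a tilt $\lambda$ with $v/4\le p_\lambda-p\le4v$, so that $\lambda\asymp\kappa/\theta$. Define
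$$Q_{s,s'}(y,x)=e^{\lambda(x-y)}M^{-(s'-s)}K_{s,s'}(y,x),\qquad q_s=Q_{0,s}(0,\cdot).$$
Then $\mathbb Eq_s=b_s$.

Fix $a\ge2$ and a positive integer $r\le1/\lambda$. Write $\|\cdot\|_a$ for the $L^a(\mathbb P)$ norm, and put
$$\mathfrak m(s)=\sup_B\|q_s(B)\|_a,$$
where $B$ runs over half-open intervals of length $r$. Divide space-time into the cells
$$\square_{i,z}=\{(j,y):\ ir^2\le j<(i+1)r^2,\ \ zr\le y-jp_\lambda<(z+1)r\}.$$

**Lemma 10.** For every deterministic $g$ supported on finitely many rows,
$$\Big\|\sum_{j,y}(\omega_{j,y}-p)q_j(y)g(j,y)\Big\|_a^2\le C(\kappa r)^{-1/a}\,r^2\sum_i\mathfrak m(ir^2)^2\sum_z\sup_{\square_{i,z}}g^2,$$
where $C$ depends on $a$ but not on $r$.

*Proof.* Consider two walks $S,S'$ with the same starting point in the same environment. Under the annealed law, $|S_j-S_j'|$ has drift $2\kappa$ when the walks coincide and drift zero otherwise. Hence
$$2\kappa\sum_{j<r^2}\mathbb P(S_j=S_j')=\mathbb E|S_{r^2}-S'_{r^2}|\le r.\tag{15}$$

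Fix a starting point $(ir^2,y)\in\square_{i,z'}$, and put
$$X=r^{-2}\sum_{(j,x)\in\square_{i,z}}K_{ir^2,j}(y,x)^2\in[0,1].$$
By (15), $\mathbb EX\le1/(2\kappa r)$. Since $(p_\lambda-p)r^2\le r$, Hoeffding's inequality also gives $\mathbb EX\le Ce^{-c(z-z')^2}$.

Because $M\ge e^{\lambda p}$, the tilting factor from $(ir^2,y)$ to any point of $\square_{i,z}$ is at most $e^{|z-z'|+2}$. Use $X^{a/2}\le X$ and the geometric mean of the two bounds on $\mathbb EX$. This gives
$$\Big\|\Big(\sum_{(j,x)\in\square_{i,z}}Q_{ir^2,j}(y,x)^2\Big)^{1/2}\Big\|_a\le Cr(\kappa r)^{-1/(2a)}e^{-|z-z'|}.$$

Now $q_j(x)=\sum_yq_{ir^2}(y)Q_{ir^2,j}(y,x)$. Apply Minkowski's inequality conditionally on $q_{ir^2}$, and then group the starting points according to $z'$. We obtain
$$\Big\|\sum_{(j,x)\in\square_{i,z}}q_j(x)^2\Big\|_{a/2}\le C(\kappa r)^{-1/a}r^2\,\mathfrak m(ir^2)^2.\tag{16}$$

The sum in the lemma is a martingale when the sites are revealed row by row, one at a time. By Burkholder's inequality, its squared norm is at most $C\|\sum q_j(y)^2g(j,y)^2\|_{a/2}$. Summing (16) over cells finishes the proof. ∎

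The next lemma shows that atoms have size $(\kappa\sqrt s)^{-1}$, as they do in the solvable flow of [BW].

**Lemma 11.** For each $a\ge2$ there is a constant $R_0$ such that, with $r=\lceil R_0/\kappa\rceil$,
$$\mathfrak m(s)\le C(1+s/r^2)^{-1/2}\qquad(0\le s\le4\ell).\tag{17}$$
For each integer $d\ge2$,
$$\sum_y\mathbb Eq_s(y)^d\le C(1+\kappa^2s)^{-(d-1)/2}\qquad(0\le s\le4\ell),\tag{18}$$
$$\sup_y\mathbb Eq_s(y)^d\le C\kappa(\kappa^2s)^{-d/2}\qquad(\ell/3\le s\le4\ell).\tag{19}$$

*Proof.* Given $B$, (5) provides an integer $x$ with $q_s(B)\le Cr\sum_yq_s(y)b_{r^2}(x-y)$. Revealing the rows successively gives
$$\sum_yq_s(y)b_{r^2}(x-y)=b_{s+r^2}(x)+\sum_{j<s}\sum_y(\omega_{j,y}-p)q_j(y)g(j,y),$$
where
$$g(j,y)=M^{-1}\big(e^\lambda b_n(x-y-1)-b_n(x-y)\big),\qquad n=s+r^2-1-j.$$

Let $N=\lceil s/r^2\rceil$. For $j<s$ in the $i$-th layer of cells, $n+1\asymp(N-i)r^2$. So (4) gives
$$\sum_z\sup_{\square_{i,z}}g^2\le Cr^{-4}\big((N-i)^{-3/2}+\lambda^2r^2(N-i)^{-1/2}\big).$$
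By Lemma 10, with $C$ independent of $R_0$,
$$\mathfrak m(s)^2\le\frac C{N+1}+CR_0^{-1/a}\sum_{i<N}\mathfrak m(ir^2)^2\big((N-i)^{-3/2}+\lambda^2r^2(N-i)^{-1/2}\big).\tag{20}$$

We have
$$\sum_{i<N}\frac{(N-i)^{-3/2}}{i+1}\le\frac C{N+1},\qquad\sum_{i<N}\frac{(N-i)^{-1/2}}{i+1}\le\frac{C\log(N+1)}{\sqrt N}.$$
For fixed $R_0$ we have $\lambda r\asymp1/\theta$ and $N\le C\theta^{4-\varepsilon}$, so
$$\lambda^2r^2\sqrt N\log(N+1)=O(\theta^{-\varepsilon/2}\log\theta).\tag{21}$$
Choose $R_0$ large, and then take $\theta$ large. Starting from $\mathfrak m(0)=1$, induction on $s$ in (20) gives $\mathfrak m(s)^2\le C_1/(N+1)$. This is (17).

For (18), take $a=2d-1$ and put $n=1+s/r^2$. Let $B_z=sp_\lambda+[zr,(z+1)r)$. By (4), $\mathbb Eq_s(B_z)\le Cn^{-1/2}e^{-c|z|/\sqrt n}$. Therefore
$$\sum_y\mathbb Eq_s(y)^d\le\sum_z\big(\mathbb Eq_s(B_z)\big)^{1/2}\big(\mathbb Eq_s(B_z)^{2d-1}\big)^{1/2}\le Cn^{1/4}\,n^{-(2d-1)/4},$$
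which is (18).

For (19), apply Jensen's inequality to the probability vector $K_{0,r^2}(0,\cdot)$. Using spatial stationarity, we get
$$\mathbb Eq_s(x)^d\le\sum_yb_{r^2}(y)\big(e^{\lambda y}M^{-r^2}\big)^{d-1}\,\mathbb EQ_{r^2,s}(0,x-y)^d .$$
Since $\lambda r\to0$, the weight in front of the expectation is at most $Cr^{-1}e^{-|y-r^2p_\lambda|/(2r)}$. By (17), the expectations sum to at most $C(s/r^2)^{-d/2}$ over any interval of length $r$. This gives (19). ∎

**Lemma 12.** Let $\ell\le L\le4\ell$, and let $x$ be an integer with $v/4\le x/L-p\le4v$. Choose $\lambda$ with $p_\lambda=x/L$, and put
$$W=\lambda\sqrt L\,e^{LJ(x/L)}K_{0,L}(0,{\ge}x).$$

(a) There is a constant $c_1>0$ such that $\mathbb P(W<c_1)$ is negligible.

(b) For $0\le j<L$ and $j_*=\min(j,L-1-j)$,
$$\sum_y\mathbb E\Big(\frac{\partial W}{\partial\omega_{j,y}}\Big)^{k+1}\le C\kappa\,\theta^{-k-1}(1+\kappa^2j_*)^{-k/2}.$$

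*Proof.* (a) Fix $a$, and take $r$ from Lemma 11. Define $W'\le W$ by replacing $K_{0,L}(0,{\ge}x)$ with the average of $K_{0,L}(0,{\ge}x')$ over $x\le x'<x+r$. Since $r\ll1/\lambda\ll\sqrt L$, (5) gives
$$\mathbb EW'\ge\lambda\sqrt L\sum_{y\ge x+r}b_L(y)e^{-\lambda(y-x)}\ge2c_1,$$
with $c_1$ independent of $a$.

Revealing the rows successively, $W'-\mathbb EW'$ has the form in Lemma 10, with
$$0\le g(j,y)\le C\lambda\sqrt L\;r^{-1}\sum_{x\le x'<x+r}b_{L-1-j}(x'-1-y).$$
Let $N=\lceil L/r^2\rceil$. By (4), on $\square_{i,z}$ we have
$$g\le C\lambda\sqrt L\,r^{-1}(N-i)^{-1/2}e^{-c|z|/\sqrt{N-i}}.$$
In the last two layers, this bound comes from summing (4) over $x'$. Lemma 10, (17) and (21) now give
$$\|W'-\mathbb EW'\|_a^2\le C\lambda^2L\sum_{i<N}\frac{(N-i)^{-1/2}}{i+1}\le C\theta^{-\varepsilon/2}\log\theta .$$
Since $a$ is arbitrary, Markov's inequality proves (a).

(b) By (14), the derivative is at most $C\lambda\sqrt L\,q_j(y)\,\hat q_{L-1-j}(x-1-y)$. Here $\hat q$ is the tilted kernel of the reversed environment, and the two factors are independent. Put $d=k+1$. Apply (18) to the factor with the shorter duration and (19) to the other. The sum is then at most
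$$C(\lambda\sqrt L)^d\,\kappa(\kappa^2L)^{-d/2}(1+\kappa^2j_*)^{-k/2}.$$
Since $\lambda/\kappa\asymp1/\theta$, this proves (b). ∎

## 5. Exchanging environments: proof of Theorem 6

We will use the following observation twice. Let $W_i\ge0$ be random variables, and let $(\pi_i)$ be a deterministic probability vector. Markov's inequality applied to $\sum_i\pi_i\mathbf 1_{W_i<c}$ gives
$$\mathbb P\Big(\sum_i\pi_iW_i<c/2\Big)\le2\sup_i\mathbb P(W_i<c).\tag{22}$$

### 5.1 Only typical slopes contribute

Let $\mathcal J=[s,s']\subset[0,t]$ be an integer interval of length $L$. By (13),
$$Z=\sum_{y,x}K_{0,s}(0,y)\,K_{s,s'}(y,{\ge}x)\,\hat K_{s',t}(x,m).\tag{23}$$
Call $(x-y)/L$ the *slope* of a term. Let $Z_{\mathcal J}^\delta$ be the sum of the terms whose slope is within $\delta v$ of $\gamma$.

**Lemma 13.** If $L\ge\ell$, then $Z-Z_{\mathcal J}^{1/2}\le e^{-\theta/2}Z$ outside an event of negligible probability.

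*Proof.* We first prove a lower bound valid at all scales. Suppose $\ell\le L\le t$ and $|x/L-\gamma|\le v/2$. Then, outside an event of negligible probability,
$$K_{0,L}(0,{\ge}x)\ge e^{-LJ(x/L)}\,\theta^{-CL/\ell}.\tag{24}$$
To see this, split $L$ into lengths $L_i\in[\ell,2\ell]$. Split $x$ into integers $x_i$ with $|x_i-L_ix/L|\le1$. By monotonicity in the starting point, the left side of (24) is at least the product of the corresponding tails. Lemma 12(a) applies to each factor, because $\ell v\to\infty$. There are at most $\theta^{A_0}$ factors. Finally, $\lambda\sqrt{L_i}\le C\theta$ and $L_iJ(x_i/L_i)\le L_iJ(x/L)+C$. This proves (24).

Choose intervals $[0,t]=\mathcal J_0\supset\mathcal J_1\supset\dots\supset\mathcal J_n=\mathcal J$, each at least half as long as its predecessor, with $n\le C\log\theta$. Put $\delta_i=i\theta^{-1/4}\le1/2$. Note that $Z^0_{\mathcal J_0}=Z$.

Fix $i$. For this step, write $\mathcal J_i=[s,s']$, and let $L$ and $L'$ be the lengths of $\mathcal J_i$ and $\mathcal J_{i+1}$. Use (13) to expand each middle factor of $Z_{\mathcal J_i}^{\delta_i}$ with respect to $\mathcal J_{i+1}$. Let $E_i$ be the sum of the terms in which the slopes on $\mathcal J_i$ and $\mathcal J_{i+1}$ differ by more than $\theta^{-1/4}v$. All terms are non-negative, so
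$$Z_{\mathcal J_{i+1}}^{\delta_{i+1}}\ge Z_{\mathcal J_i}^{\delta_i}-E_i.\tag{25}$$

Condition on the rows outside $[s,s')$. Put
$$Y=\sum K_{0,s}(0,y)\,e^{-LJ((x-y)/L)}\,\hat K_{s',t}(x,m),$$
where the sum is over the pairs $(y,x)$ retained in $Z_{\mathcal J_i}^{\delta_i}$. By (22) and (24), outside an event of negligible probability,
$$Z\ge\tfrac12\theta^{-CL/\ell}\,Y.\tag{26}$$

Next we bound the conditional mean of $E_i$. Fix a retained pair $(y,x)$, and choose $\lambda$ with $p_\lambda=(x-y)/L$. The three factors in (13) are independent. Under the means of the two outer factors, $\Xi=(y'-y)+(x-x')$ is $\mathrm{Binomial}(L-L',p)$. The mean of the middle factor is at most $e^{-\lambda(x-y-\Xi)}M^{L'}$. The two slopes differ by $|\Xi-(L-L')p_\lambda|/L'$.

The terms of (13) counted in $E_i$ therefore have mean at most
$$e^{-LJ(p_\lambda)}\sum_{|\xi-(L-L')p_\lambda|>\theta^{-1/4}vL'}b_{L-L'}(\xi)\ \le\ 2e^{-LJ(p_\lambda)}e^{-\theta^{-1/2}v^2L}.$$
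The last step is Hoeffding's inequality, with $L'\ge L/2$. Since $v^2\ell\asymp\theta^{2-\varepsilon}$, the conditional mean of $E_i$ is at most $2Y\exp(-c\theta^{3/2-\varepsilon}L/\ell)$.

By Markov's inequality and (26), $E_i\le e^{-\theta}Z$ outside an event of negligible probability. Summing (25) over $i$ proves the lemma. ∎

### 5.2 Replacement

Replace the entries with law $\mu$ by entries with law $\mu'$, row by row and one site at a time. Only finitely many sites matter.

Group the rows into consecutive blocks with lengths in $[\ell,2\ell]$. For a given block, let $\mathcal J$ be the block enlarged by $\ell$ on each side and intersected with $[0,t]$. Its length lies in $[\ell,4\ell]$.

The environments just before and just after the replacement of this block are admissible. By Lemma 13, in both of them we may replace $\mathbb E\varphi(\log Z)$ by $\mathbb E\varphi(\log Z^{1/2}_{\mathcal J})$ with negligible error.

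Condition on the rows outside $\mathcal J$. By (23),
$$Z_{\mathcal J}^{1/2}=Y'\,\overline W,\qquad\overline W=\sum_i\pi_iW_i.$$
Here the number $Y'\ge0$ and the probability vector $\pi$ depend only on the outside rows. Each $W_i$ is a translate of a variable $W$ from Lemma 12. If $Y'=0$ there is nothing to compare, so assume $Y'>0$.

Define $\Phi(w)=\varphi(\log(Y'w))$ for $w\ge c_1/2$. Extend $\Phi$ to $[0,c_1/2)$ by its Taylor polynomial of degree $k$ at $c_1/2$. Then $|\Phi|\le C$, and $\Phi^{(k)}$ is Lipschitz with constant $C\|\varphi\|_*$. Both bounds are uniform in $Y'$. By Lemma 12(a) and (22), we may replace $\varphi(\log(Y'\overline W))$ by $\Phi(\overline W)$ in both environments, again with negligible error.

Consider one site $(j,y)$ of the block, with all other entries fixed. Then $\overline W=\overline W_0+\omega\overline D$, where $\omega=\omega_{j,y}$ and
$$\overline D=\sum_i\pi_i\frac{\partial W_i}{\partial\omega_{j,y}}\ge0.$$
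Interpolate $\omega\mapsto\Phi(\overline W_0+\omega\overline D)$ by a polynomial of degree at most $k$, using the node $0$ with multiplicity $k$ and the node $1$. On $[0,1]$, the interpolation error is at most
$$C\|\varphi\|_*\,\overline D^{\,k+1}\,\omega^k(1-\omega).$$
The polynomial has the same mean under $\mu$ and $\mu'$. Under both laws, $\mathbb E[\omega^k(1-\omega)]\le\kappa$. Replacing this site therefore changes $\mathbb E\Phi(\overline W)$ by at most $C\kappa\|\varphi\|_*\mathbb E\overline D^{\,k+1}$.

By (14), $\overline D$ does not depend on row $j$. So Lemma 12(b) applies even while that row is only partly replaced. Together with Jensen's inequality for $\pi$, it bounds the total cost of row $j$ by
$$C\|\varphi\|_*\,\kappa^2\theta^{-k-1}\big(1+\kappa^2\min(\ell,\,j,\,t-1-j)\big)^{-k/2}.$$

Sum over $0\le j<t$, using $t\kappa^2\asymp T$ and $\kappa^2\ell\asymp\theta^{4-\varepsilon}$. The total is at most
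$$C\|\varphi\|_*\,\theta^{-k-1}\big(T\theta^{-2k+k\varepsilon/2}+\log\theta\big).$$
There are at most $\theta^{A_0}$ blocks, so the negligible errors remain negligible after summation. This proves Theorem 6, and with it all the results of Section 1. ∎
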